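\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\htt}{ht}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\vol}{vol}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\eps}{\varepsilon}

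\title{The second moment of adjoint $L$-functions on $\GL(3)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11F66; Secondary 11F70, 58J51}

\begin{document}

\begin{abstract}
We bound the mean square of the degree eight adjoint $L$-functions of cusp
forms on $\SL_3(\Z)$, at a fixed point of the critical line, as the spectral
parameter ranges over a large ball. The bound has the strength of the
Lindel\"of hypothesis, and with harmonic weights it has the predicted power
of the logarithm.

The proof combines Ginzburg's integral on $G_2$, a mean value formula on the
minimal nilpotent cone, and a construction of test vectors in the Kirillov
model.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Overview}
The adjoint $L$-function of a cuspidal automorphic representation $\pi$ of
$\GL_n$ over $\Q$ is the quotient
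$L(z,\Ad\pi)=L(z,\pi\times\tilde\pi)/\zeta(z)$. Its values on the critical
line measure how evenly the mass of a cusp form is distributed, when that mass
is tested against Epstein series. One would like to show that
\begin{equation}\label{eq:moment}
  \sum_{\pi\in\cF}|L(\tfrac12+it,\Ad\pi)|^2
\end{equation}
is not much larger than the cardinality of the family $\cF$, as the
Lindel\"of hypothesis predicts.

For $n=2$ this is the second moment of the symmetric square. Iwaniec--Michel
\cite{IM} obtained the expected bound in the level aspect, and Khan--Young
\cite{KY} obtained it in short spectral windows. For $n=3$, the $L$-function
has degree eight, and its coefficient at a prime $p$ is the Fourier
coefficient $A_\pi(p,p)$. The spectral large sieve inequalities of Young
\cite{Yo} and Blomer--Buttcane \cite{BB} concern instead the coefficients
$A_\pi(m,1)$. A proof by duality would call for the analytic continuation of
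$L(z,\Ad\pi\times\Ad\pi')$, which is not available.

In this article we prove the expected bound for \eqref{eq:moment} when $n=3$,
in the spectral aspect.

\subsection{The family}
Let $\pi$ be a cuspidal automorphic representation of $\PGL_3$ over $\Q$ that
is unramified at every finite place. The infinitesimal character of
$\pi_\infty$ is given by an unordered triple $\mu=(\mu_1,\mu_2,\mu_3)$ of
complex numbers with sum zero. If $\pi$ is generated by a Hecke--Maass form,
then $\mu$ is the usual spectral parameter, and the Laplace eigenvalue is
$1-\frac12\sum\mu_i^2$.

Let $\cF(T)$ be the set of such $\pi$ with $\max|\mu_i|\le T$. We do not
assume that $\pi_\infty$ is spherical or tempered. By the Weyl law \cite{Mi},
the number of Hecke--Maass forms in $\cF(T)$ is $\asymp T^5$.

\subsection{Statement of main result}
\begin{theorem}\label{thm:main}
Fix $t\in\R$. For $T\ge2$,
\begin{equation}\label{eq:main}
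  \sum_{\pi\in\cF(T)}\frac{|L(\frac12+it,\Ad\pi)|^2}{L(1,\Ad\pi)}
  \ll_t
  \begin{cases}
    T^5(\log T)^3&\text{if }t=0,\\
    T^5\log T&\text{if }t\ne0.
  \end{cases}
\end{equation}
\end{theorem}

Li \cite{Li} showed that $L(1,\Ad\pi)\ll_\eps T^\eps$ for $\pi\in\cF(T)$. The
weights may thus be removed:

\begin{corollary}\label{cor:lindelof}
For $t\in\R$ and $\eps>0$,
\[
  \sum_{\pi\in\cF(T)}|L(\tfrac12+it,\Ad\pi)|^2\ll_{t,\eps}T^{5+\eps}.
\]
The same bound holds for $L(\frac12+it,\pi\times\tilde\pi)$.
\end{corollary}

\begin{remark}
The analytic conductor of $\Ad\pi$ is typically $\asymp T^6$, so the convexity
bound gives $T^{8+\eps}$ in place of $T^{5+\eps}$. We are not aware of an
earlier improvement of that exponent.
\end{remark}

\begin{remark}
The powers of $\log T$ in \eqref{eq:main} are those that random matrix theory
predicts for a family of symplectic type (see \cite{KS} for $t=0$). We prove
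only the upper bound, and we do not track its dependence upon $t$.
\end{remark}

\subsection{Application to quantum variance}
Let $\mathcal E(h,s):=\sum_v\|vh\|^{-3s}$ be the Epstein series on
$\SL_3(\Z)\backslash\SL_3(\R)$, where $v$ runs over the primitive integral row
vectors. For $\delta>0$, let $\cF_\delta(T)$ consist of the spherical
$\pi\in\cF(T)$ with $|\mu_i-\mu_j|\ge\delta T$ for $i\ne j$. Let $\phi_\pi$
be a Hecke--Maass form of norm one in $\pi$.

\begin{corollary}\label{cor:variance}
For $t\in\R$, $\delta>0$ and $T\ge2$,
\[
  \sum_{\pi\in\cF_\delta(T)}L(1,\Ad\pi)\,
  \bigl|\langle\mathcal E(\cdot,\tfrac12+it)\phi_\pi,\phi_\pi\rangle\bigr|^2
  \ll_{t,\delta}T^2(\log T)^3.
\]
\end{corollary}

These matrix elements are therefore $O(T^{-3/2+\eps})$ in weighted mean
square. This is the rate that the Lindel\"of hypothesis would give for each of
them.

\subsection{Comparison with earlier work}
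Ginzburg \cite{Gi} discovered that $L(z,\Ad\pi)$ is represented by the
integral of a cusp form against the restriction to $\SL_3$ of an Eisenstein
series on $G_2$. His integral has been used to study the poles of the
$L$-function (see \cite{HZ}). We rederive it in \S\ref{sec:unfolding} in the
coordinates that we need.

Bounding a second moment of periods by Bessel's inequality and a choice of
test vector is a familiar technique. See Bernstein--Reznikov \cite{BR} for
triple products, and Blomer \cite{Bl} and Jana \cite{Ja} for
$L(z,\pi\times\pi_0)$ with $\pi_0$ fixed. In rank one, Nelson \cite{N1}
expresses quantum variance sums as integrals of fixed theta functions along a
translate of a diagonal subgroup, with the size of the family governed by the
translation. We use a translate of $\SL_3$ in $G_2$ in the same way. Our test
vectors are related to the analytic newvectors of Jana--Nelson \cite{JN}. To
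control them, we use that the Lie algebra acts on the Kirillov model by
differential operators, as in \cite{Jac,N2}.

\subsection{Discussion of method}
Let $F$ be Ginzburg's Eisenstein series at a point of the unitary axis. We
keep its inducing data bounded, and translate it by an element
$g_T\in G_2(\R)$. For a cusp form $\varphi\in\pi$ with Whittaker function $W$,
one has, up to values of $\zeta$,
\[
  \int_{\SL_3(\Z)\backslash\SL_3(\R)}\varphi(h)F(hg_T)\,dh
  =L(\tfrac12+it,\Ad\pi)\,I(W),
\]
where $I(W)$ is an archimedean integral. Theorem \ref{thm:main} follows once
we know that
\begin{enumerate}
\item[(i)] the cuspidal projection of $h\mapsto F(hg_T)$ has squared norm at
most the stated power of $\log T$, and
\item[(ii)] each $\pi\in\cF(T)$ contains a vector with
$|I(W)|^2\gg T^{-5}\|W\|^2$.
\end{enumerate}

Both assertions come from the fact that $\SL_3$ has an open orbit on the
minimal nilpotent cone $\cO$ of $G_2$. For (i), we bound $|F|^2$ essentially
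by $\|X\|^{-3}$, where $X$ is the shortest lattice vector on $\cO$. The
lattice vectors in the open orbit satisfy a mean value formula of Siegel's
type \cite{Si}, and that formula is insensitive to translation by $g_T$. Since
balls in $\cO$ have volume $\asymp r^3$, only a logarithm remains. The other
lattice vectors are removed by subtracting constant terms, which does not
change the cuspidal projection.

For (ii), we note that $g_T^{-1}\mathfrak{sl}_3g_T$ converges to a subalgebra
that still has an open orbit on $\cO$. This singles out a rescaled basis of
$\mathfrak{sl}_3$. The Capelli identity shows that a suitable bump function in
the Kirillov model has bounded derivatives with respect to that basis,
uniformly for $\pi\in\cF(T)$.

\subsection{Organization of this paper}
We collect local and global preliminaries in \S\ref{sec:local} and
\S\ref{sec:global}. Assertions (i) and (ii) are Propositions \ref{prop:global}
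and \ref{prop:local}. They are proved in \S\ref{sec:translate} and
\S\ref{sec:test}, which may be read in either order. We combine them in
\S\ref{sec:deduction}.

\subsection{General notation}
Throughout, $t$ is fixed, and implied constants may depend upon it. Set
\[
  z_0:=\tfrac12+it,\qquad
  j:=\begin{cases}1&\text{if }t=0,\\0&\text{if }t\ne0,\end{cases}\qquad
  M(r):=r^{3/2}\log^j(2+r).
\]
We write $e(x):=e^{2\pi ix}$ and $d^\times y:=dy/|y|$.

Set $H:=\SL_3(\R)=\PGL_3(\R)$, $\fh:=\mathfrak{sl}_3(\R)$ and
$\Gamma:=\SL_3(\Z)$. The matrix units are denoted $E_{ik}$. Let $U\le H$ be
the upper triangular unipotent subgroup, with Lebesgue measure in the matrix
entries. For $u\in U$, we write $u_1,u_2$ for the entries just above the
diagonal and set $\psi(u):=e(u_1-u_2)$. For $y_1,y_2\in\R^\times$, let
$d(y_1,y_2)\in H$ be the diagonal element that multiplies $E_{12}$ by $y_1$
and $E_{23}$ by $y_2$ under conjugation. The adjoint action is written
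$(g,X)\mapsto g\cdot X$.

\section{Local preliminaries}\label{sec:local}

\subsection{The group $G_2$}\label{sec:G2}
Let $G$ be the group of real points of the Chevalley group of type $G_2$, with
Lie algebra $\mathfrak g$ and standard maximal compact subgroup $K$. Let
$\alpha$ and $\beta$ be the short and long simple roots, and
$\nu:=3\alpha+2\beta$ the highest root. The long root subgroups generate a
copy of $\SL_3$. We identify it with $H$ so that $E_{12},E_{23},E_{13}$ are
Chevalley basis vectors for $\beta,3\alpha+\beta,\nu$. Then
$\Gamma\le G(\Z)$, and the diagonal subgroup of $H$ is a maximal torus of $G$.
For $d=d(y_1,y_2)$, one has $\beta(d)=y_1$ and $\alpha(d)^3=y_2/y_1$.

We choose the signs of the Chevalley basis vectors
$X_\alpha,X_{\alpha+\beta},X_{2\alpha+\beta}$ so that
\begin{equation}\label{eq:X0}
  X_0:=\exp(X_\alpha)\cdot E_{12}
  =E_{12}+X_{\alpha+\beta}+X_{2\alpha+\beta}+E_{23}.
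\end{equation}
The translation of interest is
\begin{equation}\label{eq:gT}
  g_T:=\exp(X_\alpha)\,d(T^3,1).
\end{equation}
The element $d(T^3,1)^{-1}$ acts on vectors of weight $a\alpha+b\beta$ by
$T^{a-3b}$. In particular, $g_T^{-1}\cdot X_0=T^{-3}E_{12}$.

Let $V$ be the seven-dimensional representation of $G$. Its weights are $0$,
$\pm\alpha$, $\pm(\alpha+\beta)$, $\pm(2\alpha+\beta)$. Fix a $G(\Z)$-stable
lattice in $V$ spanned by weight vectors, and let $v_0$ be its basis vector of
weight zero. Then $H$ fixes $v_0$, and $\fh$ is the annihilator of $v_0$ in
$\mathfrak g$. Equip $\mathfrak g$ and $V$ with $K$-invariant Euclidean norms
for which the weight spaces are orthogonal and $\|E_{13}\|=1$. Since
$\exp(-X_\alpha)v_0-v_0$ has weight $\alpha$,
\begin{equation}\label{eq:v0}
  \|g_T^{-1}v_0\|\ll T.
\end{equation}

\subsection{The minimal cone}\label{sec:cone}
The orbit $\cO:=G\cdot E_{13}$ has dimension six and is stable under
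$\R^\times$. Its unit sphere $S$ is a single $K$-orbit. Being a coadjoint
orbit, $\cO$ carries a $G$-invariant measure $dX$, and dilation by $r$
multiplies that measure by $|r|^3$. Hence
\begin{equation}\label{eq:ball}
  \vol\{X\in\cO:\|X\|\le r\}=c\,r^3
\end{equation}
for some constant $c>0$.

The short root spaces span an $H$-stable complement to $\fh$. The resulting
projection of $X_0$ to $\fh$ is the regular nilpotent element $E_{12}+E_{23}$.
It follows that the stabilizer of $X_0$ in $H$ is
\[
  U_0:=\{u\in U:u_1=u_2\}.
\]
By comparing dimensions, we see that $h\mapsto h^{-1}\cdot X_0$ identifies
$U_0\backslash H$ with an open subset of $\cO$. Fix a Haar measure on $H$, and
give $U_0\backslash U$ the measure $d(u_1-u_2)$. The restriction of $dX$ to
the open orbit is $H$-invariant. We may thus normalize $dX$ to agree there
with the quotient measure on $U_0\backslash H$.

\subsection{Sections}
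By a \emph{section} we mean a family of smooth functions $f_z:\cO\to\C$,
indexed by $z\in\C$, such that
\[
  f_z(rX)=|r|^{-z-1}f_z(X)\qquad(r\in\R^\times)
\]
and such that $z\mapsto f_z|_S\in C^\infty(S)$ is entire. A set of sections is
\emph{bounded} if it is bounded in $C^\infty(S)$, locally uniformly in $z$.

\subsection{The Kirillov model}
Let $\sigma$ be the space of smooth vectors in a generic irreducible unitary
representation of $H$. We realize $\sigma$ in its Whittaker model, so that
$W(uh)=\psi(u)W(h)$ for $W\in\sigma$. Let $P_1\le H$ be the subgroup of
matrices with bottom row $(0,0,*)$.

\begin{lemma}[{\cite{JS,Ba,Jac}}]\label{lem:kirillov}
The norm given by $\|W\|^2:=\int_{U\backslash P_1}|W|^2$, taken with respect
to a right invariant measure, is finite and $H$-invariant. Every smooth
function on $P_1$ that transforms on the left under $U$ by $\psi$ and has
compact support modulo $U$ is the restriction of a unique $W\in\sigma$.
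\end{lemma}

\section{Global preliminaries}\label{sec:global}

\subsection{Cusp forms}\label{sec:cusp}
Let $\pi\in\cF(T)$. To each $W\in\pi_\infty$ corresponds a rapidly decreasing
cusp form $\varphi_W$ on $\Gamma\backslash H$ such that for nonzero integers
$m_1,m_2$,
\begin{equation}\label{eq:fourier}
  \int_{U(\Z)\backslash U}\varphi_W(uh)\,e(-m_1u_1+m_2u_2)\,du
  =\frac{A_\pi(|m_1|,|m_2|)}{|m_1m_2|}\,W(d(m_1,m_2)h).
\end{equation}
Here $A_\pi$ is multiplicative, and $A_\pi(p^i,p^k)$ is the trace of the
Satake parameter of $\pi_p$ on the irreducible representation of $\SL_3(\C)$
with Dynkin labels $(i,k)$. Rankin--Selberg theory \cite{JS} gives
\begin{equation}\label{eq:petersson}
  \|\varphi_W\|^2=c\,L(1,\Ad\pi)\,\|W\|^2,
\end{equation}
where $c>0$ depends only upon the choice of measures.

\subsection{Reduction theory}\label{sec:reduction}
Let $B$ be the standard Borel subgroup of $G$. Let $P$ be the stabilizer of
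the line $\R E_{13}$, and $Q$ that of the plane $\R E_{13}+\R E_{23}$. These
are the standard maximal parabolic subgroups whose Levi factors contain
$\alpha$ and $\beta$, respectively. For $R\in\{P,Q,B\}$, let $N_R$ be the
unipotent radical, and let $F_R$ be the constant term along $N_R$ of a
function $F$ on $G(\Z)\backslash G$.

For $y=ndk$ in Iwasawa coordinates, with $d$ positive, set
$\alpha(y):=\alpha(d)$, and define $\beta(y)$ and
$\nu(y)=\alpha(y)^3\beta(y)^2$ likewise. Fix $c_0\in(0,1/2)$ small enough that
\[
  \fS:=\{y\in G:\alpha(y)\ge c_0,\ \beta(y)\ge c_0\}
\]
meets every $G(\Z)$-orbit. By \cite{Bo}, there is $c_1>1$ with the following
property. Suppose that $y,\gamma y\in\fS$ with $\gamma\in G(\Z)$. If
$\beta(y)>c_1$, then $\gamma\in P(\Z)$; if $\alpha(y)>c_1$, then
$\gamma\in Q(\Z)$.

Let $\chi_P,\chi_Q,\chi_B$ be the characteristic functions of the sets defined
by
\[
  \min_{\delta\in P(\Z)}\beta(\delta y)>c_1,\qquad
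  \min_{\delta\in Q(\Z)}\alpha(\delta y)>c_1,\qquad
  \min(\alpha(y),\beta(y))>c_1.
\]
Each $\chi_R$ is left-invariant by $R(\Z)N_R$.

\begin{lemma}\label{lem:reduction}
One has $\chi_B=\chi_P\chi_Q$. Moreover, for $y\in\fS$:
\begin{enumerate}
\item[(i)] If $\chi_R(\gamma y)=1$ with $\gamma\in G(\Z)$, then
$\gamma\in R(\Z)$.
\item[(ii)] If $\chi_P(y)=0$, then $\beta(y)\ll1$. If $\chi_Q(y)=0$, then
$\alpha(y)\ll1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $P(\Z)$ preserves $\alpha^3\beta^2$, and it transforms $\alpha$ as
the modular group transforms the imaginary part. Thus $\beta(\delta y)$ is
least when $\alpha(\delta y)$ is greatest, and that greatest value lies
between $\sqrt3/2$ and $\max(\alpha(y),\alpha(y)^{-1})$. The same holds for
$Q$, with the invariant $\alpha^2\beta$ and with the roles of $\alpha,\beta$
exchanged. The upper bound gives the first assertion and (ii). The lower bound
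and the defining property of $c_1$ give (i).
\end{proof}

\subsection{Eisenstein series}\label{sec:eis}
The set $\cX:=G(\Z)\cdot E_{13}$ consists of the primitive vectors of the
Chevalley lattice that lie on $\cO$. For a section $f$ and $\Re z>2$, set
\[
  E(y,f_z):=\sum_{X\in\cX}f_z(y^{-1}\cdot X).
\]
This is the Eisenstein series induced from the character $|\nu|^{z+1}$ of $P$.
The modulus character of $P$ is $|\nu|^3$, so the unitary axis is
$\Re z=1/2$. The series continues meromorphically in $z$, with values in the
functions of uniform moderate growth, and is holomorphic on that axis. This is
due to Langlands \cite{La} for $K$-finite sections and to Lapid \cite{Lap} for
smooth ones. We set
\begin{equation}\label{eq:F}
  F(y):=\partial_z^jE(y,f_z)\big|_{z=z_0}.
\end{equation}

\begin{lemma}\label{lem:growth}
For each $A\ge0$, one has on $\fS$ that
\[
  F\ll M(\nu),\qquad F-F_P\ll_A\beta^{-A}M(\nu),\qquad
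  F-F_Q\ll_A\alpha^{-A}M(\nu),
\]
uniformly for $f$ in a bounded set of sections.
\end{lemma}

\begin{proof}
Suppose first that $f$ is $K$-finite. The half-sum of the positive roots is
$\rho=\frac32\nu+\frac12\alpha$. Set
$\lambda:=(z-\frac12)\nu-\frac12\alpha$. The constant term of $E$ along $N_B$
is a sum of six terms $c_w(k,z)\,d^{\,w\lambda+\rho}$, indexed by the Weyl
elements $w$ with $w\alpha>0$. For $\Re z=1/2$,
\[
  \Re(w\lambda+\rho)=\tfrac32\nu-\tfrac12(w\alpha-\alpha),\qquad
  w\alpha-\alpha\in\{0,\ \beta,\ \alpha+\beta\}.
\]
Each of the six characters is therefore $O(\nu^{3/2})$ on $\fS$.

We claim that the $c_w$ are holomorphic at $z_0$. If $t\ne0$, then the six
characters are distinct, and the claim follows from the holomorphy of $E$. If
$t=0$, then they coincide in pairs, and the sum over each pair is holomorphic.
The pairs are represented by $w=1,\ s_\beta,\ s_\alpha s_\beta$. For these
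$w$, the coefficient $c_w$ is obtained from $f_z$ by applying at most two rank
one intertwining operators, with parameters $s=z$ and $s=3z-1$. Such an
operator is $\zeta(s)/\zeta(s+1)$ times a real integral that converges for
$\Re s>0$. It is thus holomorphic at $s=1/2$, and the claim follows.

The constant term $F_B$ is consequently a sum of the above characters
multiplied by polynomials of degree $\le j$ in $\log d$. The cuspidal support
of $F$ is concentrated along $B$. By \cite[Lem I.4.1]{MW}, which bounds an
automorphic form on a Siegel set in terms of its cuspidal exponents, we obtain
$F\ll M(\nu)$ on $\fS$. Equivalently,
\begin{equation}\label{eq:ht}
  F(y)\ll M(\htt(y))\ \text{ on }G,\qquad
  \htt(y):=\max_{X\in\cX}\|y^{-1}\cdot X\|^{-1}.
\end{equation}

In general, $F$ depends continuously and equivariantly upon the $j$-jet of $f$
at $z_0$. These jets form a smooth Fr\'echet representation of moderate growth
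and finite length. By the Casselman--Wallach theorem \cite{BK}, each jet is a
finite sum of convolutions of $K$-finite jets with Schwartz functions on $G$.
Such convolutions preserve \eqref{eq:ht}. Thus \eqref{eq:ht} holds for every
section, and hence for every derivative of $F$. It is uniform on bounded sets
by the Banach--Steinhaus theorem.

Finally, the roots in $N_P$ are $\gg\beta$ on $\fS$, and those in $N_Q$ are
$\gg\alpha$. The remaining two estimates follow from the bounds for the
derivatives by the usual partial integration \cite[Lem I.2.10]{MW}.
\end{proof}

\subsection{Integral orbits}\label{sec:orbits}
We use the following double coset decomposition.

\begin{lemma}[{\cite{Gi}}]\label{lem:two-orbits}
The group $\SL_3(\Q)$ has exactly two orbits on $P(\Q)\backslash G(\Q)$, that
is, on the rational lines in $\cO$.
\end{lemma}

Since $X_0\notin\fh$, the two orbits are those of $\Q E_{13}$ and $\Q X_0$. In
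particular, the rational points of $\cO\cap\fh$ are the nilpotent matrices of
rank one. Set $\cX':=\cX\setminus\fh$.

\begin{lemma}\label{lem:orbits}
The $\Gamma$-orbits on $\cX'$ are represented without repetition by
\[
  X(a,b,c,k):=c\,(a^3E_{12}+a^2bX_{\alpha+\beta}+ab^2X_{2\alpha+\beta}
  +b^3E_{23})+kE_{13},
\]
where $a,b,c\ge1$, $(a,b)=1$, and $k$ runs over the reduced residues modulo
$c$. The stabilizer in $H$ of this vector is the kernel $U_{a,b}$ of the map
$\lambda_{a,b}:U\to\R$ given by $\lambda_{a,b}(u):=b^3u_1-a^3u_2$.
\end{lemma}

\begin{proof}
For $X=X(a,b,c,k)$ and $u\in U$, the commutation relations give
\begin{equation}\label{eq:Uaction}
  u\cdot X=X+c\,\lambda_{a,b}(u)E_{13}.
\end{equation}
Every element of $\SL_3(\Q)$ is the product of an element of $\Gamma$ and an
upper triangular matrix. By Lemma \ref{lem:two-orbits} and \eqref{eq:X0},
every element of $\cX'$ is therefore $\Gamma$-equivalent to some $X(a,b,c,k)$
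with $a,b$ coprime nonzero integers, $c\in\Q^\times$ and $k\in\Q$. Conversely,
such a vector lies on $\cO$. It is integral and primitive exactly when $c,k$
are coprime integers.

Its projection to $\fh$ is an upper triangular regular nilpotent matrix. An
element of $H$ that carries one such vector to another must therefore be upper
triangular. The four diagonal elements of $\Gamma$ allow us to arrange in just
one way that $a,b,c>0$. Since $\lambda_{a,b}(U(\Z))=\Z$, the remaining
assertions follow from \eqref{eq:Uaction}.
\end{proof}

We give $U_{a,b}$ the Haar measure for which its integral points have covolume
one. The quotient measure on $U_{a,b}\backslash U$ is then $d\lambda_{a,b}$.
For an integer $m\ne0$, the element $d:=d(mb^3,ma^3)$ conjugates $U_{a,b}$ to
$U_0$ and satisfies
\begin{equation}\label{eq:rescale}
  d\cdot X(a,b,c,0)=cma^3b^3X_0,\qquad
  \int_{U_{a,b}\backslash H}\Psi(d\,h)\,dh
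  =|m|^3(ab)^6\int_{U_0\backslash H}\Psi(h)\,dh.
\end{equation}
Indeed, the substitution contributes $|m|^{-1}$ on $U_{a,b}\backslash U$ and
the modulus $(m^2a^3b^3)^2$ on $U\backslash H$.

\subsection{A mean value estimate}
\begin{lemma}\label{lem:mean}
For each measurable $\Phi:\cO\to[0,\infty)$ and each $g\in G$,
\[
  \int_{\Gamma\backslash H}\sum_{X\in\cX'}\Phi(g^{-1}h^{-1}\cdot X)\,dh
  \ll\int_\cO\Phi(X)\,dX.
\]
The implied constant is independent of $\Phi$ and $g$.
\end{lemma}

\begin{proof}
Since $dX$ is $G$-invariant, we may assume that $g=1$. We unfold using Lemma
\ref{lem:orbits}. By \eqref{eq:Uaction}, the contribution of an orbit does not
depend upon $k$. By \eqref{eq:rescale} with $m=1$, it is at most
$(ab)^6(ca^3b^3)^{-3}\int_\cO\Phi$. There are at most $c$ values of $k$, and
$\sum_{a,b,c}c^{-2}(ab)^{-3}$ converges.
\end{proof}

\subsection{Ginzburg's integral}\label{sec:unfolding}
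\begin{lemma}[{\cite{Gi}}]\label{lem:ginzburg}
Let $\pi\in\cF(T)$, $W\in\pi_\infty$ and $g\in G$, and let $f$ be a section.
Suppose that $\Re z$ is large and that
\begin{equation}\label{eq:I}
  I(z):=\int_{U_0\backslash H}W(h)\,f_z(g^{-1}h^{-1}\cdot X_0)\,dh
\end{equation}
converges absolutely. Then
\begin{equation}\label{eq:ginzburg}
  \int_{\Gamma\backslash H}\varphi_W(h)E(hg,f_z)\,dh
  =\frac{2L(z,\Ad\pi)}{\zeta(z+1)\zeta(2z)\zeta(3z)}\,I(z).
\end{equation}
\end{lemma}

\begin{proof}
Each vector in $\cX\cap\fh$ is fixed by a maximal unipotent subgroup of $H$
defined over $\Q$. These vectors contribute nothing, by cuspidality.

Consider the orbit of $X(a,b,c,k)$. By Fourier expansion in $\lambda_{a,b}$,
the average of $\varphi_W$ over $U_{a,b}(\Z)\backslash U_{a,b}$ is the sum of
the coefficients \eqref{eq:fourier} with $(m_1,m_2)=(mb^3,ma^3)$ and $m\ne0$.
By \eqref{eq:Uaction}, we may replace $k$ by $0$ at the cost of a factor
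$e(mk/c)$. We then apply \eqref{eq:rescale} and the homogeneity of $f_z$. The
terms $m$ and $-m$ agree after summation over $k$, so the left side of
\eqref{eq:ginzburg} equals
\[
  2I(z)\sum_{(a,b)=1}\sum_{m\ge1}\frac{A_\pi(mb^3,ma^3)}{(ma^3b^3)^z}
  \sum_{c\ge1}\frac1{c^{z+1}}\sum_{\substack{k\bmod c\\(k,c)=1}}e(mk/c).
\]
The sum over $c$ and $k$ is $\zeta(z+1)^{-1}\sum_{l\mid m}l^{-z}$. Apart from
the factor $2I(z)/\zeta(z+1)$, we obtain an Euler product whose factor at $p$
is
\[
  \sum_{i\equiv k\ (3)}A_\pi(p^i,p^k)\,x^{\max(i,k)}
  (1+x+\dots+x^{\min(i,k)}),\qquad x:=p^{-z}.
\]
This is the graded character of the harmonic polynomials on
$\mathfrak{sl}_3(\C)$. The basic invariants have degrees $2$ and $3$, so it
equals $(1-x^2)(1-x^3)L(z,\Ad\pi_p)$; see \cite{Ko,Gi}.
\end{proof}

\section{Estimates for translated Eisenstein series}\label{sec:translate}

\subsection{Statement of result}
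\begin{proposition}\label{prop:global}
Let $F$ be attached as in \eqref{eq:F} to a section $f$. Let $T\ge2$, and let
$\varphi_1,\varphi_2,\dots$ be nonzero, pairwise orthogonal, rapidly
decreasing cusp forms on $\Gamma\backslash H$. Then
\[
  \sum_i\frac1{\|\varphi_i\|^2}
  \Bigl|\int_{\Gamma\backslash H}\varphi_i(h)F(hg_T)\,dh\Bigr|^2
  \ll(\log T)^{1+2j},
\]
uniformly for $f$ in a bounded set of sections.
\end{proposition}

The function $h\mapsto F(hg_T)$ need not be square-integrable. We replace it
by a variant of its Arthur truncation \cite{Ar}, in which we subtract only
those constant terms that are orthogonal to the cusp forms on $H$.

\subsection{A partial truncation}
Define subsets of $G(\Z)$ by
\begin{align*}
  \Delta_P&:=\{\gamma:\gamma^{-1}\cdot E_{13}\in\fh\},\\
  \Delta_Q=\Delta_B&:=\{\gamma:\gamma^{-1}\cdot E_{13}\in\fh
  \text{ and }\gamma^{-1}\cdot E_{23}\in\fh\}.
\end{align*}
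Each $\Delta_R$ is stable under $R(\Z)$ on the left and $\Gamma$ on the right.
For $h\in\Gamma\backslash H$, set
\[
  C_R(h):=\sum_{\gamma\in R(\Z)\backslash\Delta_R}(\chi_RF_R)(\gamma hg_T),
  \qquad
  F^\sharp(h):=F(hg_T)-C_P(h)-C_Q(h)+C_B(h).
\]
By Lemma \ref{lem:reduction}(i), each sum has at most one nonzero term. By
Lemma \ref{lem:growth}, each $C_R$ has moderate growth.

\begin{lemma}\label{lem:orthogonal}
One has $\int_{\Gamma\backslash H}\varphi\,C_R=0$ for each rapidly decreasing
cusp form $\varphi$ and each $R\in\{P,Q,B\}$.
\end{lemma}

\begin{proof}
For $\gamma\in\Delta_R$, set $N_\gamma:=H\cap\gamma^{-1}N_R\gamma$. We claim
that $N_\gamma$ contains the unipotent radical of a proper rational parabolic
subgroup of $H$.

If $R=P$, then $\gamma^{-1}P\gamma$ is conjugate to $P$ under $\SL_3(\Q)$, by
Lemma \ref{lem:two-orbits}. The claim follows because $U\le N_P$. If $R$ is
$Q$ or $B$, then the Lie algebra of $N_\gamma$ contains
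$\gamma^{-1}\cdot(\Q E_{13}+\Q E_{23})$. This is a plane in $\fh$ whose
nonzero elements are nilpotent matrices of rank one. Those matrices have a
common image or a common kernel, so the plane is the nilradical of a maximal
parabolic subalgebra. The claim follows.

Since $N_\gamma$ is unipotent and defined over $\Q$, it is either the radical
just found or a maximal unipotent subgroup of $H$. In both cases, the constant
term of $\varphi$ along $N_\gamma$ vanishes. Now group the terms of $C_R$ into
$\Gamma$-orbits and unfold, which is justified by absolute convergence. The
function $h\mapsto(\chi_RF_R)(\gamma hg_T)$ is left-invariant by $N_\gamma$,
and the stabilizer $\Gamma\cap\gamma^{-1}R\gamma$ normalizes $N_\gamma$. Each
orbit thus contributes zero.
\end{proof}

\subsection{A pointwise bound}
\begin{lemma}\label{lem:pointwise}
There is a constant $C\ge1$ such that, with
\[
  \Phi(X):=\begin{cases}
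    M(1/\|X\|)^2&\text{if }C^{-1}T^{-5}\le\|X\|\le C,\\
    0&\text{otherwise},
  \end{cases}
\]
one has
\[
  |F^\sharp(h)|^2\ll1+\sum_{X\in\cX'}\Phi(g_T^{-1}h^{-1}\cdot X).
\]
\end{lemma}

\begin{proof}
Choose $\gamma\in G(\Z)$ so that $y:=\gamma hg_T$ lies in $\fS$ and has
unipotent part in a fixed compact set. Abbreviate $\alpha:=\alpha(y)$, and
similarly for $\beta$ and $\nu$. The vectors $X_1:=\gamma^{-1}\cdot E_{13}$
and $X_2:=\gamma^{-1}\cdot E_{23}$ belong to $\cX$, and
\begin{equation}\label{eq:norms}
  \|g_T^{-1}h^{-1}\cdot X_1\|=\nu^{-1},\qquad
  \|g_T^{-1}h^{-1}\cdot X_2\|\asymp(\alpha^3\beta)^{-1}.
\end{equation}

We first show that
\begin{equation}\label{eq:cutoff}
  X_1\notin\fh\implies\alpha\beta\ll T,\qquad
  X_2\notin\fh\implies\alpha\ll T.
\end{equation}
The lattice vector $v:=\gamma v_0$ satisfies
$\|y^{-1}v\|=\|g_T^{-1}v_0\|\ll T$, by \eqref{eq:v0}. The weights of $V$ are
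totally ordered; let $\omega$ be the lowest one that occurs in $v$. The
corresponding component of $v$ has norm $\gg1$ and is unchanged by $N_B$.
Writing $d$ for the diagonal part of $y$, we deduce that
$\omega(d)^{-1}\ll T$. If $X_1\notin\fh$, then $E_{13}v\ne0$, which forces
$\omega\le-\alpha-\beta$. If $X_2\notin\fh$, then $E_{23}v\ne0$, which forces
$\omega\le-\alpha$. Since $y\in\fS$, we obtain \eqref{eq:cutoff}.

By Lemma \ref{lem:reduction}(i), only the coset of $\gamma$ can contribute to
$C_R(h)$. There are three cases.

\emph{Case 1: $X_1\notin\fh$.} Then $F^\sharp(h)=F(y)\ll M(\nu)$, and
$1\ll\nu\ll T^3$ by \eqref{eq:cutoff}. By \eqref{eq:norms}, the term $X=X_1$
gives the required bound.

\emph{Case 2: $X_1\in\fh$ and $X_2\notin\fh$.} Then
$F^\sharp(h)=(F-\chi_PF_P)(y)$. By Lemmas \ref{lem:reduction}(ii) and
\ref{lem:growth}, this is $O(\beta^{-10}M(\nu))$. By \eqref{eq:cutoff}, we
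have $\alpha\ll T$. If $\beta\ge T^2$, it follows that $F^\sharp(h)\ll1$.
Otherwise $1\ll\alpha^3\beta\ll T^5$ and $F^\sharp(h)\ll M(\alpha^3\beta)$, so
the term $X=X_2$ gives the required bound.

\emph{Case 3: $X_1,X_2\in\fh$.} Then
\[
  F^\sharp(h)=(F-\chi_PF_P-\chi_QF_Q+\chi_P\chi_QF_B)(y).
\]
The difference $F_Q-F_B$ is the average of $F-F_P$ over $N_Q(\Z)\backslash N_Q$,
and $\fS$ is stable under $N_Q$. Hence $F_Q-F_B\ll_A\beta^{-A}M(\nu)$. Using
Lemma \ref{lem:reduction}(ii) when $\chi_P(y)=0$, we see that
$F^\sharp(h)\ll_A\beta^{-A}M(\nu)$. In the same way,
$F^\sharp(h)\ll_A\alpha^{-A}M(\nu)$. Together these give $F^\sharp(h)\ll1$.
\end{proof}

\subsection{Completion of the proof}
By Lemma \ref{lem:orthogonal} and Bessel's inequality, the sum in Proposition
\ref{prop:global} is at most $\int_{\Gamma\backslash H}|F^\sharp|^2$. By
Lemmas \ref{lem:pointwise} and \ref{lem:mean}, followed by \eqref{eq:ball},
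that integral is
\[
  \ll1+\int_{C^{-1}T^{-5}}^{C}r^{-3}\log^{2j}(2+1/r)\,r^2\,dr
  \ll(\log T)^{1+2j}.
\]
This proves Proposition \ref{prop:global}.

\section{Estimates for the local integral}\label{sec:test}

\subsection{Statement of result}
\begin{proposition}\label{prop:local}
For each sufficiently large $T$ there is a section $f$, belonging to a bounded
set independent of $T$, with the following property. Let $\sigma$ be a generic
irreducible unitary representation of $H$ whose infinitesimal character
satisfies $\max|\mu_i|\le T$. Then there exists $W\in\sigma$ such that the
integral $I(z)$ of \eqref{eq:I}, with $g=g_T$, converges absolutely for
$\Re z>2$ and extends holomorphically to $\Re z>0$, and
\[
  \|W\|^2\ll T^{-4},\qquad|I(z_0)|^2\gg T^{-9}.
\]
\end{proposition}

Throughout this section, implied constants are independent of $T$ and
$\sigma$.

\subsection{A rescaled basis}
Set $\eta:=1/T$, and consider the following basis of $\fh$:
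\begin{alignat*}{2}
  Y_1&:=T^3E_{13},\qquad&Y_5&:=T^{-1}(E_{11}-2E_{22}+E_{33}),\\
  Y_2&:=T(E_{12}+E_{23}),\qquad&Y_6&:=T^{-3}E_{21},\\
  Y_3&:=E_{23},\qquad&Y_7&:=T^{-2}(E_{32}-E_{21}),\\
  Y_4&:=E_{11}-E_{33},\qquad&Y_8&:=T^{-3}E_{31}.
\end{alignat*}

\begin{lemma}\label{lem:basis}
Each $\tilde Y_i:=g_T^{-1}\cdot Y_i$ is a polynomial in $\eta$. One has
$\tilde Y_4=Y_4$. For $i=1,2,3,5,6,7,8$, the value of $\tilde Y_i$ at $\eta=0$
is a nonzero root vector, for the respective roots
\[
  \nu,\quad2\alpha+\beta,\quad3\alpha+\beta,\quad\alpha,\quad
  -\beta,\quad-\alpha-\beta,\quad-\nu.
\]
The structure constants of $\fh$ in the basis $Y_i$ are $O(1)$.
\end{lemma}

\begin{proof}
The element $\exp(-X_\alpha)$ fixes $Y_1,Y_3,Y_4,Y_6,Y_8$. It sends $TY_5$ to
$TY_5-2X_\alpha$. By \eqref{eq:X0}, it sends $E_{12}+E_{23}$ to
$E_{12}-X_{\alpha+\beta}+X_{2\alpha+\beta}$.

Since $\ad(X_\alpha)^3E_{12}=6E_{23}$, the invariance of the Killing form
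gives $\ad(X_\alpha)^3E_{32}=-6E_{21}$. The image of $E_{32}-E_{21}$ under
$\exp(-X_\alpha)$ is therefore a sum of nonzero root vectors for
$-3\alpha-\beta$, $-2\alpha-\beta$ and $-\alpha-\beta$, with no component
along $E_{21}$.

We now apply $d(T^3,1)^{-1}$, which scales the weight $a\alpha+b\beta$ by
$T^{a-3b}$, and obtain the stated limits. The vectors $\tilde Y_i$ are
continuous and linearly independent for all $\eta\in[0,1]$, which gives the
last assertion.
\end{proof}

In particular, if $h$ is a product of boundedly many exponentials
$\exp(x_iY_i)$ with $x_i\ll1$, then the matrices of $\Ad(h^{\pm1})$ in the
basis $Y_i$ are bounded, as are their derivatives of each order in the $x_i$.

\subsection{Application of the Capelli identity}
Let $\ell:\sigma\to\C$ be the Whittaker functional $\ell(W):=W(1)$.

\begin{lemma}\label{lem:capelli}
For each $i$, one has $\ell\circ Y_i=\ell\circ R_i$, where $R_i$ is a
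noncommutative polynomial in $Y_4,Y_5,Y_6$ of degree at most three with
coefficients $O(1)$.
\end{lemma}

\begin{proof}
With $\kappa:=2\pi\sqrt{-1}$, one has
\begin{equation}\label{eq:whittaker}
  \ell\circ E_{12}=\kappa\ell,\qquad\ell\circ E_{23}=-\kappa\ell,\qquad
  \ell\circ E_{13}=0.
\end{equation}
We may thus take $R_1=R_2=0$ and $R_3=-\kappa$. It remains to treat $i=7,8$.

Regard $\sigma$ as a $\mathfrak{gl}_3$-module on which the center acts by
zero. Set $D_i:=E_{ii}+i-2$. Each $D_i/T$ is a linear combination of
$1,Y_4,Y_5$ with coefficients $O(1)$, while
\begin{equation}\label{eq:D1D3}
  D_1-D_3=Y_4-2.
\end{equation}
Let $x$ be a scalar variable, and let $Z$ be the matrix with diagonal entries
$D_i+x$ and off-diagonal entries $E_{ik}$. By Capelli's identity (see
\cite{HU}), the row determinant
\[
  \sum_{\tau\in S_3}\sgn(\tau)Z_{1\tau(1)}Z_{2\tau(2)}Z_{3\tau(3)}
\]
is central. It acts on $\sigma$ by $\prod_i(x+\mu_i)=x^3+s_2x+s_3$, where
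$s_2\ll T^2$ and $s_3\ll T^3$. We compose with $\ell$ and apply
\eqref{eq:whittaker}. Since $D_1$ commutes with $E_{23}$ and $E_{32}$, we
obtain
\[
  \ell\circ\Bigl(\prod_i(D_i+x)+\kappa E_{32}(D_1+x)-\kappa E_{21}(D_3+x)
  -\kappa^2E_{31}\Bigr)=(x^3+s_2x+s_3)\,\ell.
\]
Set $\Sigma:=s_2-D_1D_2-D_1D_3-D_2D_3$. The coefficient of $x$ gives
\[
  \kappa\,\ell\circ(E_{32}-E_{21})=\ell\circ\Sigma.
\]
Division by $T^2$ settles the case $i=7$. Inserting this relation into the
constant coefficient gives
\[
  \kappa^2\,\ell\circ E_{31}
  =\ell\circ\bigl(D_1D_2D_3+\Sigma D_1+\kappa E_{21}(D_1-D_3)-s_3\bigr).
\]
In view of \eqref{eq:D1D3}, division by $T^3$ settles the case $i=8$.
\end{proof}

\subsection{The test vector}
For $x=(x_4,x_5,x_6)\in\R^3$, set
\[
  p(x):=\exp(x_4Y_4)\exp(x_5Y_5)\exp(x_6Y_6).
\]
These elements form a subgroup of $P_1$. The map $x\mapsto Up(x)$ is a chart
on $U\backslash P_1$, in which the invariant measure is $\asymp T^{-4}\,dx$ on
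each fixed compact set.

Fix $w\in C_c^\infty(\R^3)$. By Lemma \ref{lem:kirillov}, there is a unique
$W\in\sigma$ that satisfies $W(p(x))=w(x)$ and vanishes on
$P_1\setminus Up(\R^3)$.

\begin{lemma}\label{lem:vector}
Let $D$ be a fixed monomial in $Y_1,\dots,Y_8$.
\begin{enumerate}
\item[(i)] One has $\|DW\|\ll T^{-2}$.
\item[(ii)] Let $y\in\R^\times$, and let $h$ be a product of at most five
exponentials $\exp(x_iY_i)$ with $|x_i|\le1$. Then
$(DW)(d(y,y)h)\ll(1+|y|)^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $W'\in\sigma$ and $p\in P_1$. Write $p\cdot Y_i=\sum_kc_{ik}(p)Y_k$.
By Lemma \ref{lem:capelli},
\[
  (Y_iW')(p)=\sum_kc_{ik}(p)\,\ell\bigl(R_k\,\sigma(p)W'\bigr).
\]
The right side is a linear combination of derivatives at $p$ of the
restriction of $W'$ to $P_1$. Thus $Y_i$ does not enlarge the support of that
restriction.

Moreover, $Y_i$ acts on the function $x\mapsto W'(p(x))$ by a differential
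operator of order at most three. By Lemmas \ref{lem:basis} and
\ref{lem:capelli}, the coefficients of that operator and their derivatives are
$O(1)$ on fixed compact sets. By iteration, the restriction of $DW$ to $P_1$
is $O(1)$ and is supported on a subset of $U\backslash P_1$ of measure
$O(T^{-4})$. This gives (i).

(ii) The Sobolev inequality on the unit cube in the variables $x$ gives
\[
  |W'(1)|\ll T^2\sum_{D'}\|D'W'\|\qquad(W'\in\sigma),
\]
where $D'$ runs over the monomials of degree at most two in $Y_4,Y_5,Y_6$.
Take $W':=\sigma(d(y,y)h)DW$. Conjugation by $d(y,y)^{-1}$ fixes $Y_4$ and
$Y_5$ and multiplies $Y_6$ by $y$. Conjugation by $h^{-1}$ has bounded matrix
in the basis $Y_i$. Since the norm is $H$-invariant, (ii) follows from (i).
\end{proof}

\subsection{The section}
We now write $x=(x_3,x')\in\R^5$ with $x'=(x_5,x_6,x_7,x_8)$. Set
\[
  h'(x'):=\exp(x_5Y_5)\cdots\exp(x_8Y_8),\qquad h(x):=\exp(x_3Y_3)\,h'(x'),
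\]
and
\[
  \xi_\eta(x):=\bigl(g_T^{-1}h(x)^{-1}g_T\bigr)\cdot E_{12}\in\cO.
\]
By Lemma \ref{lem:basis}, $\xi_\eta(x)$ extends to a smooth function of
$(\eta,x)\in[0,1]\times\R^5$. At $(0,0)$ its value is $E_{12}$, which has
weight $\beta$. Its partial derivatives there with respect to the five
coordinates of $x$ are nonzero vectors of weights
\[
  \nu,\quad\alpha+\beta,\quad0,\quad-\alpha,\quad-3\alpha-\beta.
\]
These six vectors are linearly independent. By the inverse function theorem,
there is $\tau_0\in(0,1)$ such that for $0\le\eta\le\tau_0$, the map
\[
  \R^\times\times(-\tau_0,\tau_0)^5\to\cO,\qquad(r,x)\mapsto r\,\xi_\eta(x)
\]
is an open embedding. In these coordinates,
$dX=|r|^3J_\eta(x)\,d^\times r\,dx$, where $J_\eta(x)$ is positive and smooth
in $(\eta,x)$.

Let $\phi_0$ be the second derivative of a nonzero element of
$C_c^\infty(-\tau_0,\tau_0)$. Its Fourier transform
$\hat\phi_0(y):=\int\phi_0(x)e(-xy)\,dx$ is entire, is not identically zero,
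decays rapidly on $\R$, and is $O(y^2)$. We may therefore choose the function
$w$ so that
\begin{equation}\label{eq:w}
  \int_0^\infty\hat\phi_0(y)\,y^{z_0-2}\,w(\log y,0,0)\,d^\times y=1.
\end{equation}

Let $\tau\in(0,\tau_0)$ be a constant, to be fixed below. Let $\phi_1\ge0$ be
a smooth function of integral one supported in $[-\tau,\tau]^4$. For
$T\ge1/\tau_0$, we define
\[
  f_z(r\,\xi_\eta(x)):=|r|^{-z-1}\,\frac{\phi_0(x_3)\phi_1(x')}{J_\eta(x)},
\]
and extend $f_z$ by zero to $\cO$. This is a section. It depends smoothly upon
$\eta\in[0,\tau_0]$, so it stays in a bounded set as $T$ varies.

\subsection{Completion of the proof}
We have $d(y,y)\cdot X_0=yX_0$ and $g_T^{-1}\cdot X_0=T^{-3}E_{12}$. The
element $h=d(y,y)h(x)$ therefore satisfies
\[
  g_T^{-1}h^{-1}\cdot X_0=y^{-1}T^{-3}\xi_\eta(x).
\]
Such elements account for the whole support of $f_z$. By \S\ref{sec:cone} and
the $G$-invariance of $dX$, it follows that
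\[
  I(z)=T^{3z-6}\int_{\R^\times}\int_{\R^5}W(d(y,y)h(x))\,
  \phi_0(x_3)\phi_1(x')\,|y|^{z-2}\,dx\,d^\times y.
\]
The Whittaker function in the integrand is bounded as $y\to0$, by Lemma
\ref{lem:vector}(ii), and decays rapidly as $|y|\to\infty$. The integral thus
converges absolutely for $\Re z>2$.

Since $W(d(y,y)h(x))=e(-yx_3)\,W(d(y,y)h'(x'))$, integration over $x_3$ gives
\begin{equation}\label{eq:Ifinal}
  I(z)=T^{3z-6}\int_{\R^\times}\hat\phi_0(y)\,|y|^{z-2}
  \int_{\R^4}W(d(y,y)h'(x'))\,\phi_1(x')\,dx'\,d^\times y.
\end{equation}
By Lemma \ref{lem:vector}(ii) and the estimate $\hat\phi_0(y)\ll y^2$, this
converges for $\Re z>0$. It provides the required continuation.

By Lemma \ref{lem:vector}(ii) and the mean value theorem, one has on the
support of $\phi_1$ that
\[
  W(d(y,y)h'(x'))=W(d(y,y))+O\bigl(\tau(1+|y|)^2\bigr),
\]
with implied constant independent of $\tau$. The quantity $W(d(y,y))$ equals
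$w(\log y,0,0)$ for $y>0$ and vanishes for $y<0$. By \eqref{eq:w} and
\eqref{eq:Ifinal},
\[
  I(z_0)=T^{3z_0-6}\bigl(1+O(\tau)\bigr).
\]
We fix $\tau$ small enough that $|I(z_0)|\ge\frac12T^{-9/2}$. The bound for
$\|W\|$ is the case $D=1$ of Lemma \ref{lem:vector}(i). This proves
Proposition \ref{prop:local}.

\section{Deduction of the main theorem}\label{sec:deduction}

\subsection{The second moment}
\begin{proof}[Proof of Theorem \ref{thm:main}]
The left side of \eqref{eq:main} increases with $T$, so we may assume that $T$
is large. Let $f$ be the section furnished by Proposition \ref{prop:local},
and define $F$ by \eqref{eq:F}. For $\pi\in\cF(T)$, let $W_\pi$ and $I_\pi$ be
the vector and the integral that the same proposition attaches to
$\pi_\infty$. The cusp forms $\varphi_\pi:=\varphi_{W_\pi}$ are pairwise
orthogonal.

By meromorphic continuation, \eqref{eq:ginzburg} holds with $g=g_T$ for
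$\Re z>0$. Its left side is holomorphic at $z_0$, and $I_\pi(z_0)\ne0$.

If $t\ne0$, then the three zeta values in \eqref{eq:ginzburg} are finite and
nonzero at $z_0$. Thus $L(z,\Ad\pi)$ is holomorphic there, and we evaluate
both sides. If $t=0$, then $L(z,\Ad\pi)$ is holomorphic at $z_0$ because
$\zeta(1/2)\ne0$. The factor $1/\zeta(2z)$ has a simple zero there, and we
differentiate both sides once. In either case,
\[
  \int_{\Gamma\backslash H}\varphi_\pi(h)F(hg_T)\,dh
  =c(t)\,L(z_0,\Ad\pi)\,I_\pi(z_0),
\]
where $c(t)\ne0$ depends only upon $t$. By \eqref{eq:petersson} and
Proposition \ref{prop:local},
\[
  \frac1{\|\varphi_\pi\|^2}
  \Bigl|\int_{\Gamma\backslash H}\varphi_\pi(h)F(hg_T)\,dh\Bigr|^2
  \gg T^{-5}\,\frac{|L(z_0,\Ad\pi)|^2}{L(1,\Ad\pi)}.
\]
We sum over $\pi\in\cF(T)$ and apply Proposition \ref{prop:global} to obtain
\eqref{eq:main}.
\end{proof}

\subsection{The variance}
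\begin{proof}[Proof of Corollary \ref{cor:variance}]
We may assume that $\delta T>1$. A non-tempered generic spherical unitary
representation has two parameters at distance less than $1$, so $\mu$ is
purely imaginary for $\pi\in\cF_\delta(T)$. Rankin--Selberg unfolding and
Stade's formula \cite{St} give
\[
  \bigl|\langle\mathcal E(\cdot,z_0)\phi_\pi,\phi_\pi\rangle\bigr|
  \ll\frac{|L(z_0,\Ad\pi)|}{L(1,\Ad\pi)}
  \prod_{i\ne k}
  \left|\frac{\Gamma((z_0+\mu_i-\mu_k)/2)}{\Gamma((1+\mu_i-\mu_k)/2)}\right|,
\]
where $\Gamma$ now denotes the gamma function. By Stirling's formula, the
product is $O_\delta(T^{-3/2})$. The required bound follows from Theorem
\ref{thm:main}.
\end{proof}

\end{document}
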